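\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[colorlinks, citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notion}[theorem]{}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Cs}{{\rm C}^*}
\newcommand{\K}{\mathrm{K}}
\newcommand{\uK}{\underline{\mathrm{K}}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\KK}{\mathrm{KK}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
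\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spn}{span}

\begin{document}

\title[Classification with real rank zero]{Total K-theory, ideal-related KK-theory and the classification of $\cZ$-stable $\Cs$-algebras of real rank zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the separable, nuclear, $\cZ$-stable $\Cs$-algebras of real rank zero and stable rank one whose ideals satisfy the UCT. The ideal lattice is arbitrary, and no presentation as an inductive limit or as an extension is assumed. The K-pure algebras in this class are classified by ordered scaled total K-theory, which proves the strong conjecture of An and Liu under $\cZ$-stability and the UCT for ideals. In general, two such algebras are isomorphic exactly when there is an ideal-related KK-equivalence between them which respects the order and scale of $\K_0$. As an application, we characterize the $\cZ$-stable AF algebras abstractly.
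\end{abstract}

\maketitle

\section*{Introduction}

The classification program for nuclear $\Cs$-algebras began with non-simple algebras of real rank zero \cite{Ell}. Its later progress has been uneven. Unital, simple, separable, nuclear algebras are classified under two hypotheses, $\cZ$-stability and the Universal Coefficient Theorem (UCT); see \cite{Lin3,TWW,CGSTW} and the references there. For separable, nuclear, $\mathcal O_\infty$-stable algebras with arbitrary ideal lattice, Kirchberg's theorem gives a classification by ideal-related KK-theory \cite{Kir,G2}. For non-simple stably finite algebras, the known theorems start from a presentation of the algebra as an inductive limit or an extension of a particular kind.

The main theorem of this type in real rank zero is due to Dadarlat and Gong \cite{DG}. They classified the A$\mathcal{HD}$ algebras of real rank zero, which are limits of dimension drop algebras and of homogeneous algebras of low dimension, by ordered scaled total K-theory. Further building blocks were treated in \cite{ALZ}. An and Liu \cite{AL} showed that total K-theory does not classify all separable nuclear algebras of real rank zero and stable rank one. Their examples are not \emph{K-pure}, where $A$ is called K-pure if
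$$0\to \K_*(I)\to \K_*(A)\to \K_*(A/I)\to 0$$
is pure exact for every ideal $I$. This led them to the following, which they call the strong conjecture.

\begin{conjecture}[\cite{AL}]\label{conj}
Two separable, nuclear, {\rm K}-pure $\Cs$-algebras of real rank zero and stable rank one are isomorphic whenever their ordered scaled total {\rm K}-theories are isomorphic.
\end{conjecture}

They verified it for unital K-pure extensions of a simple A$\mathcal{HD}$ algebra by a stable one. For extensions of the same shape which are not K-pure they used the total Cuntz semigroup, and they proposed it as an invariant for the general case; see also \cite{ALL}. An, Eilers, Gong and Liu \cite{AEGL} then found non-isomorphic $\cZ$-stable ASH algebras of real rank zero and stable rank one with the same total Cuntz semigroup. They also classified the unital full extensions of A$\mathcal{HD}$ algebras with stable ideal and trivial boundary maps.

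Here we give a classification which requires no presentation. Let $\cA$ be the class of separable nuclear $\Cs$-algebras of real rank zero and stable rank one all of whose ideals satisfy the UCT. Let $\cA_\cZ$ consist of the $\cZ$-stable members of $\cA$. We prove the following.

\begin{theorem}\label{mainA}
Let $A,B\in\cA_\cZ$ be {\rm K}-pure. Then every ordered scaled $\Lambda$-isomorphism
$$(\uK(A),\uK(A)_+,\Sigma A)\cong(\uK(B),\uK(B)_+,\Sigma B)$$
is induced by an isomorphism $A\cong B$.
\end{theorem}

By the examples of \cite{AEGL}, K-pureness cannot be dropped here, even if the total Cuntz semigroup is used. The whole class is covered by a stably finite counterpart of Kirchberg's theorem.

\begin{theorem}\label{mainB}
Let $A,B\in\cA_\cZ$. Then $A\cong B$ if and only if there are a homeomorphism $\Prim(A)\cong\Prim(B)=:X$ and an invertible element of $\KK(X;A,B)$ which induces an isomorphism
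$$(\K_0(A),\K_0^+(A),\Sigma A)\cong(\K_0(B),\K_0^+(B),\Sigma B).$$
\end{theorem}

Without any purity assumption, we also show that the ordered scaled $\K_*$-group is complete for algebras in $\cA_\cZ$ with finitely many ideals, and that the ordered scaled $\K_0$-group is complete for those with $\K_1=0$. The latter settles the $\cZ$-stable case of Effros's problem \cite{Eff} of characterizing AF algebras abstractly.

\begin{theorem}\label{mainC}
A separable $\cZ$-stable $\Cs$-algebra $A$ is AF if and only if $A\in\cA$, $\K_1(A)=0$ and $\K_0(A)$ is unperforated.
\end{theorem}

The two hypotheses that we add to Conjecture \ref{conj} correspond to those of the simple theory, and we do not prove the conjecture without them. In particular, some of the algebras in \cite{DG,AL} have elementary subquotients, and so lie outside $\cA_\cZ$.

The strategy comes from Schafhauser's trace-kernel method \cite{S1,S2}, developed further in \cite{CGSTW}. That method treats full maps, using one trace-kernel ideal. In our setting a projection may be infinitesimal relative to another, so we use one trace-kernel ideal $J_k$ of the sequence algebra for each class of projections. We do not pass to a quotient, but regard the $J_k$ as a second system of distinguished ideals. Three facts make this work. First, hyperfinite approximation can be carried out at all these scales simultaneously (Lemma \ref{hyper}). Second, replacing the original ideals by the $J_k$ loses no information in ideal-related KK-theory (Lemmas \ref{compare} and \ref{Kker}). Third, absorption up to a given error involves only finitely many ideals (Lemma \ref{absorb}), so that Bentmann's UCT over finite spaces \cite{Ben} is enough. A hereditary subalgebra takes over part of the role of the trace-kernel ideal, as it does in the work of Bouwen and Gabe on simple algebras \cite{BG}. Other borrowed arguments are credited where they occur.

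Section 1 fixes notation and states the results we quote. Section 2 concerns KK-theory with finitely many distinguished ideals, and Section 3 the trace-kernel ideals. Existence and uniqueness of homomorphisms are proved in Section 4. We deduce Theorem \ref{mainA} in Section 5, and Theorems \ref{mainB} and \ref{mainC} in Section 6.

\section{Preliminaries}

Ideals are closed and two-sided unless stated otherwise. We write $A^+$ for $A$ with a new unit adjoined, and cpc for completely positive contractive. The notation $f\approx_{F,\eps}g$ means that $\|f(a)-g(a)\|<\eps$ for all $a\in F$.

\begin{notion}\label{ranks}
Real rank zero and stable rank one pass to hereditary subalgebras, quotients, stabilizations and algebras of bounded sequences. Let $E$ have both properties. Then $E$ has cancellation of projections, and $\K_*(I)\to\K_*(E)$ is injective for every ideal $I$ \cite[Proposition 4]{LR}. We regard $\K_*(I)$ as a subgroup of $\K_*(E)$. Applying this to the ideal $I/(I\cap J)$ of $E/J$ gives
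\begin{equation}\label{meet}
\K_*(I\cap J)=\K_*(I)\cap\K_*(J).
\end{equation}
Projections satisfy Riesz decomposition \cite{Zh}, so $\K_0(I)$ is generated by projections of $I$. A projection $p$ lies in $I$ if and only if $[p]\in\K_0(I)$. The scale $\Sigma E$ is the set of classes of projections of $E$.
\end{notion}

\begin{notion}\label{total}
{\bf (Total K-theory \cite{DL,DG})} The group $\uK(A)=\bigoplus_{n\ge0}\K_*(A;\mathbb Z_n)$ is a module over the Bockstein operations $\Lambda$. For $A\in\cA$, an element lies in $\uK(A)_+$ if its $\K_0$-component is the class of a projection $e\in A\otimes\cK$ and the element comes from the total K-theory of the ideal generated by $e$. We put $\K_*^+(A)=\K_*(A)\cap\uK(A)_+$. If $A$ is K-pure, then $\uK(I)\to\uK(A)$ is injective for every ideal $I$ \cite{AL}. If $R$ is separable, satisfies the UCT and has finitely generated K-theory, then $\KK(R,E)=\Hom_\Lambda(\uK(R),\uK(E))$ for every separable $E$ \cite{DL}.
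\end{notion}

\begin{notion}\label{traces}
{\bf (Traces)} For a projection $e\in E$, let $I_e$ be the closure of $\spn EeE$, and let $\T_e(E)$ be the set of lower semicontinuous traces on $I_e$ with $\tau(e)=1$. We identify it with the tracial state space of $eEe$. For $x\in\spn EeE$, the function $\tau\mapsto\tau(x)$ is affine and continuous. Put $\|x\|_{2,\tau}=\tau(x^*x)^{1/2}$. A supremum over the empty set $\T_0(E)$ is read as $0$. If $E\in\cA$, then $\T_e(E)$ is the state space of $(\K_0(I_e),[e])$, by \cite{BR,Haa} and real rank zero.
\end{notion}

\begin{lemma}\label{regular}
Let $B\in\cA_\cZ$ and let $q\in B$ be a nonzero projection.

{\rm(i)} If $y\in\K_0(I_q)$ and $\tau(y)>0$ for all $\tau\in\T_q(B)$, then $y\geq0$.

{\rm(ii)} For $t\in[0,1]$ and $\delta>0$ there is a projection $p\le q$ with $|\tau(p)-t|<\delta$ for all $\tau\in\T_q(B)$.
\end{lemma}
\begin{proof}
(i) Since all states are strictly positive on $y$, some multiple of $y$ dominates $[q]$. Hence $ny\ge0$ for all large $n$. Now use that $\K_0(B)$ is almost unperforated \cite{Ror}.

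(ii) By \cite{Ror,TW1}, $qBq\cong qBq\otimes\cZ$ contains a positive contraction whose distribution under every tracial state is Lebesgue measure on $[0,1]$. Approximate it by an element with finite spectrum and take the spectral projection of $(1-t,\infty)$.
\end{proof}

\begin{notion}\label{sequence}
{\bf (Sequence algebras)} Let $B_\infty=\ell^\infty(B)/c_0(B)$, and let $\iota:B\to B_\infty$ be the diagonal map, which is injective on total K-theory. Suppose that $B\in\cA_\cZ$ is stable. Every separable subset of $B_\infty$ lies in a corner $PB_\infty P$, where $P$ is a projection. Since the corners of $B$ are $\cZ$-stable, some unital copy of $\cZ$ in $PB_\infty P$ commutes with the given subset. Every projection has infinitely many mutually orthogonal copies orthogonal to $P$.

By \emph{the diagonal argument} we mean Kirchberg's $\eps$-test; see \cite{KR}. Impose countably many conditions on countably many bounded unknowns in $B_\infty$, each requiring that the upper limit of a coordinatewise nonnegative quantity be zero. If any finitely many of the conditions can be met up to any $\eps>0$, then all can be met exactly.
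\end{notion}

Part (i) of the next theorem goes back to Kirchberg.

\begin{theorem}[{\cite[Theorems 3.3 and 4.3]{G1}}]\label{gabe}
{\rm(i)} Let $A$ be nuclear, $\Theta:A\to E$ a homomorphism and $\chi:A\to E$ completely positive. If $\chi(a)$ lies in the ideal generated by $\Theta(a)$ for each $a\ge0$, then $\chi$ is a point-norm limit of maps $\sum_{i=1}^nT_i^*\Theta(\cdot)T_i$ with $T_i\in E$.

{\rm(ii)} Let $A$ be separable, $B$ unital, and $\varphi:A\to B_\infty$ a homomorphism. Suppose that $\varphi$ is approximately unitarily equivalent to $\eta^*\varphi$ for every $\eta:\mathbb N\to\mathbb N$ tending to infinity, where $\eta^*(b_n)=(b_{\eta(n)})$. Then $\varphi$ is unitarily equivalent to $\iota\varphi_0$ for a homomorphism $\varphi_0:A\to B$.
\end{theorem}

\begin{notion}\label{KKm}
{\bf (Ideal-related KK-theory)} An \emph{$m$-algebra} is a $\Cs$-algebra $E$ with ideals $E_1,\dots,E_m$. For $S\subset\{1,\dots,m\}$ put $E_S=\bigcap_{k\in S}E_k$, with $E_\emptyset=E$. Let $X_m$ be the set of these subsets, with the topology generated by the sets $\{S:k\in S\}$. An $m$-algebra is the same as a $\Cs$-algebra over $X_m$ in the sense of \cite{MN}, and $E_S$ corresponds to the smallest neighbourhood of $S$.

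Let $A$ and $E$ be $m$-algebras with $A$ separable. A \emph{representation} is a possibly degenerate homomorphism $A\to\cL(H)$, where $H$ is a countably generated Hilbert $E$-module. A map $f:A\to\cL(H)$ is \emph{($m$-)equivariant} if $\langle H,f(A_k)H\rangle\subset E_k$ for $k\le m$. Equivariant Kasparov cycles define the groups $\KK^*_m(A,E)=\KK_*(X_m;A,E)$. We write $\KK_m$ for the even group, and write products as compositions. Forgetting the last ideal gives a functor $\KK_{m+1}\to\KK_m$, which we omit from the notation. If $E$ is not separable, we take the limit over its separable subalgebras $E'$, with ideals $E'\cap E_k$.

The following facts hold as in ordinary KK-theory; see \cite[Chapter 12]{G2} and \cite{MN}.
\begin{itemize}
\item[(K1)] Every even class is the class $[\rho,\sigma]$ of a \emph{Cuntz pair}, that is, of two equivariant representations on $H$ whose difference takes values in $\cK(H)$. We have $[\rho,\sigma]+[\sigma,\theta]=[\rho,\theta]$. Conjugating $\rho$ by a unitary in $1+\cK(H)$ does not change the class.
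\item[(K2)] A cycle has class zero if and only if its sum with some degenerate equivariant cycle is operator homotopic to a degenerate cycle.
\item[(K3)] If $\rho-\sigma$ takes values in $\cK(H')$ for a countably generated invariant closed submodule $H'\subset H$, then restriction to $H'$ does not change $[\rho,\sigma]$. A homotopy is given by the module $\{\xi\in C([0,1],H):\xi(0)\in H'\}$.
\end{itemize}
We give $A^+$ the ideals $A_k$. By split exactness, $\KK_m^*(A^+,E)=\KK_m^*(A,E)\oplus\K_*(E)$.
\end{notion}

\begin{notion}
The graded groups $\K_*(E_S)$, with the maps induced by inclusions, form a module $\bK(E)$ over the integral incidence ring of $X_m$. This ring is noetherian. For a graded group $G$, let $i_S(G)$ be the module equal to $G$ at the subsets of $S$ and to $0$ elsewhere, with identity maps. Then $\Hom(i_S(G),N)=\Hom(G,N(S))$. For a $\Cs$-algebra $R$, let $i_S(R)$ be $R$ with $R_k=R$ for $k\in S$ and $R_k=0$ otherwise. Then $\KK_m(i_S(R),E)=\KK(R,E_S)$ \cite[Proposition 3.13]{MN}.

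Over any finite $T_0$-space $X$, the module $\bK(E)$ is defined in the same way from the smallest neighbourhoods of points. If $A\in\cA$ is an algebra over $X$, then $A$ lies in the bootstrap class $\mathcal B(X)$ \cite[Corollary 4.13]{MN}, and all its boundary maps vanish by \ref{ranks}. A morphism in $\mathcal B(X)$ is invertible if it is so on $\bK$.
\end{notion}

\begin{theorem}[{\cite[Section 5]{Ben}}]\label{UCT}
Let $A,E$ be separable algebras over a finite $T_0$-space $X$. If $A\in\mathcal B(X)$ has vanishing boundary maps, there is a natural exact sequence
$$0\to\Ext^1(\bK(A)[1],\bK(E))\to\KK_*(X;A,E)\to\Hom(\bK(A),\bK(E))\to0,$$
where $[1]$ is the shift of degree. If also $E\in\mathcal B(X)$, then every isomorphism $\bK(A)\cong\bK(E)$ lifts to a $\KK(X)$-equivalence.
\end{theorem}

The sequence remains exact for nonseparable $E$. Indeed, $\bK(A)$ is countable, so the outer terms commute with countably directed limits.

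\begin{notion}\label{filtration}
We also need the filtration used in Bentmann's proof. Let $A\in\cA$ be an $m$-algebra and $M=\bK(A)$. List the points $S_1,\dots,S_r$ of $X_m$ by nonincreasing cardinality. Put $A^{(j)}=A_{S_1}+\dots+A_{S_j}$, with ideals $A^{(j)}\cap A_k$. The image of $A^{(j)}\cap A_S$ in $A^{(j)}/A^{(j-1)}$ is everything if $S\subset S_j$, and is zero otherwise. By \ref{ranks}, the modules $M^{(j)}=\bK(A^{(j)})$ therefore form a filtration of $M$ with
$$M^{(j)}/M^{(j-1)}\cong i_{S_j}(G_j),\qquad G_j=\K_*(A^{(j)}/A^{(j-1)}).$$
\end{notion}

\section{Stable uniqueness and absorption}

In this section $A\in\cA$. Up to Lemma \ref{lift}, $A$ and $E$ are $m$-algebras for a fixed $m$.

\begin{definition}\label{negl}
A class $x\in\KK_m(A,E)$ is \emph{negligible} if for all finite $F\subset A$ and $\eps>0$ it is represented by a Cuntz pair with $\rho\approx_{F,\eps}\sigma$. We write $x\equiv y$ if $x-y$ is negligible.
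\end{definition}

By (K1), $x$ is negligible if and only if some $\hat x\in\KK_m(A,c_0(E))$ has all its coordinates equal to $x$. Hence the negligible classes form a subgroup, are preserved by composition on either side, and vanish on total K-theory. The next lemma is an ideal-related form of the identification of the closure of zero in KK with Pext; see \cite{Dad}.

\begin{lemma}\label{pext}
A class is negligible if and only if it vanishes on $\bK(A)$ and the resulting element of $\Ext^1$ restricts to zero on every finitely generated submodule.
\end{lemma}
\begin{proof}
Put $M=\bK(A)[1]$ and $N=\bK(E)$. Let $\hat x$ be as above. It vanishes on $\bK(A)$, since its coordinates do. So it belongs to $\Ext^1(M,\bigoplus N)$. For finitely generated $M'\subset M$, its restriction lies in $\Ext^1(M',\bigoplus N)=\bigoplus\Ext^1(M',N)$. The coordinates of this restriction are all equal, hence zero.

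Conversely, write $M=\mathcal P/\mathcal R$, where $\mathcal P$ is free and is the union of increasing finitely generated direct summands $\mathcal P_j$. Represent $x$ by a map $c:\mathcal R\to N$. By hypothesis, $c|_{\mathcal R\cap\mathcal P_j}$ extends to $\mathcal P_j$, hence to $\mathcal P$. Subtracting this extension, we represent $x$ by a map $c_j$ which vanishes on $\mathcal R\cap\mathcal P_j$. Then $(c_j)$ maps $\mathcal R$ into $\bigoplus N$ and defines $\hat x$.
\end{proof}

\begin{lemma}\label{compare}
Let $j:E'\to E$ be an equivariant homomorphism. Suppose that each map $\K_*(E'_S)\to\K_*(E_S)$ is split injective and that its cokernel is a $\Q$-vector space. Then:

{\rm(i)} $j_*:\KK_m^*(A,E')\to\KK_m^*(A,E)$ is injective;

{\rm(ii)} its image consists of the classes which map $\bK(A)$ into $\bK(E')$;

{\rm(iii)} if $j_*x$ is negligible, so is $x$.
\end{lemma}
\begin{proof}
Put $N'=\bK(E')$, $N=\bK(E)$ and $Q=N/N'$. Call a module $L$ \emph{rationally free} if $L\otimes\Q\cong\bigoplus_Si_S(V_S)$ for graded vector spaces $V_S$. Each $i_S(V_S)$ is projective among modules of $\Q$-vector spaces. So $\Ext^1(L,Q)=0$ for such $L$. A map $L\to Q$ is given by maps $V_S\to Q(S)$. These lift to $N(S)$ by hypothesis, so the map lifts to $N$. Consequently
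$$\Ext^1(L,N')\to\Ext^1(L,N)$$
is bijective.

The filtration of \ref{filtration} splits after tensoring with $\Q$. Thus $M=\bK(A)$ is rationally free, and (i) and (ii) follow from Theorem \ref{UCT}.

Let $M'\subset M$ be finitely generated. Its image in $M\otimes\Q$ lies in $\bigoplus i_S(V'_S)$ for some finite-dimensional $V_S'\subset V_S$. Adjoin to $M'$ finitely many elements of each $M(S)$ whose images span $V_S'$. The result is finitely generated and rationally free. Now (iii) follows from Lemma \ref{pext}.
\end{proof}

The next two lemmas follow the stable uniqueness argument of Lin and of Dadarlat and Eilers \cite{Lin2,DE}. See \cite{G2} for another ideal-related version.

\begin{lemma}\label{exp}
Let $Y\subset\cL(H)$ be finite. Let $w$ be a product of exponentials $e^{ih}$, where each $h$ is self-adjoint and commutes with $Y$ modulo $\cK(H)$. For every $\eps>0$ there is a unitary $u\in1+\cK(H)$ with $\Ad u\approx_{Y,\eps}\Ad w$.
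\end{lemma}
\begin{proof}
Each $\Ad e^{ih}$ changes the elements of $Y$ by compact operators. So by induction we may assume that $w=e^{ih}$. Let $(d_n)$ be an approximate unit of $\cK(H)$ which is quasicentral for $Y$. On the invariant Banach space $\spn Y+\cK(H)$, the uniformly bounded operators $[d_nhd_n,\cdot\,]$ converge pointwise to $[h,\cdot\,]$. Their exponentials then converge pointwise too. Take $u=\exp(id_nhd_n)$ with $n$ large.
\end{proof}

\begin{lemma}\label{stable}
Suppose that $[\rho,\sigma]\in\KK_m(A,E)$ is negligible. For finite $F\subset A$ and $\eps>0$, there are an equivariant representation $\theta$ and a unitary $u$ such that $u-1$ is compact and $\Ad u\circ(\rho\oplus\theta)\approx_{F,\eps}\sigma\oplus\theta$.
\end{lemma}
\begin{proof}
First let $[\rho,\sigma]=0$. The unital extensions of $\rho,\sigma$ to $A^+$ still have class zero. Apply (K2) and compress by the image of $1$. The added degenerate cycle becomes unitarily equivalent to $(\theta,\theta,1)$ for some $\theta$. Put $\Phi=\rho\oplus\theta$ and $\Psi=\sigma\oplus\theta$. Let $\mathcal D$ be the algebra of operators which commute with $\Phi(A)$ modulo the compact operators.

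The operator homotopy is a path in $\mathcal D$, unitary modulo the compact operators, from $1$ to a unitary $T$ with $\Ad T\circ\Phi=\Psi$. Hence $T=u_0w$, where $w$ is a product of exponentials from $\mathcal D$ and $u_0$ is a unitary with $u_0-1$ compact. Apply Lemma \ref{exp} to $w$.

In general, choose a pair $\rho'\approx_{F,\eps/2}\sigma'$ with the same class as $(\rho,\sigma)$. Apply the first case to $(\rho\oplus\sigma',\sigma\oplus\rho')$ and $\eps/2$, and add $\sigma'$ to $\theta$.
\end{proof}

Let $f:A\to\cL(H_0)$ be equivariant, cpc, and multiplicative modulo $\cK(H_0)$. The Stinespring dilation $\pi$ of its unital extension to $A^+$ acts on a module $H_0\oplus H'$. It is equivariant, because its coefficients are limits of sums of elements $\langle\xi,f(a^*\,\cdot\,b)\eta\rangle$. The projection $p$ onto $H_0$ commutes with $\pi(A)$ modulo the compact operators. So $(\pi,2p-1)$ defines a class $[f]\in\KK^1_m(A,E)$. This class is homotopy invariant, and it is zero if $f$ takes compact values.

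\begin{lemma}\label{lift}
If $[f]=0$, there are equivariant representations $\sigma$ on some $H$ and $\rho$ on $H_0\oplus H$ such that $\rho-f\oplus\sigma$ takes compact values.
\end{lemma}
\begin{proof}
The cycle also has class zero over $A^+$. Apply (K2) and compress by the image of $1$. We get a degenerate cycle $(\pi_1,2p_1-1)$ and a projection $p_2$ which commutes with $\Pi=\pi\oplus\pi_1$. The projections $p\oplus p_1$ and $p_2$ are homotopic in the commutant of $\Pi(A)$ in the Calkin algebra. Hence there is a unitary $w$, commuting with $\Pi(A)$ modulo the compact operators, such that $w^*p_2w-p\oplus p_1$ is compact. Take $\rho=w^*p_2\Pi(\cdot)w$ and $\sigma=0_{H'}\oplus p_1\pi_1$.
\end{proof}

Now let $(e_k)_{k\ge1}$ be projections which represent every Murray--von Neumann class in $A$, and put $A_k=I_{e_k}$. We need a theorem of Voiculescu type in which the number of ideals involved depends only on the permitted error. A superscript $\infty$ denotes the countably infinite repeat.

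\begin{lemma}\label{absorb}
For finite $F\subset A$ and $\eps>0$ there is an integer $m(F,\eps)$ with the following property. Let $E$ be any $\Cs$-algebra, and let $\theta,\sigma$ be representations of $A$ on Hilbert $E$-modules $L,H$. Suppose that

{\rm(a)} $\langle H,\sigma(A_k)H\rangle\subset\overline{\spn}\langle L,\theta(e_k)L\rangle$ for $k\le m(F,\eps)$;

{\rm(b)} $\theta$ vanishes on an orthogonal summand $L^0$ of $L$ with $\langle H,H\rangle\subset\overline{\spn}\langle L^0,L^0\rangle$.

\noindent Then there is a unitary $W:L^\infty\oplus H\to L^\infty$ with $\Ad W\circ(\theta^\infty\oplus\sigma)\approx_{F,\eps}\theta^\infty$.
\end{lemma}
\begin{proof}
Extend all representations unitally to $A^+$.

\emph{Step 1.} Let $G\subset A^+$ be finite and $\delta>0$. We claim that some $m$ has the following property. If (b) holds, and (a) holds for $k\le m$, then for every positive contraction $d\in\cK(H)$ there is $T\in\cL(H,L^\infty)$ with
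\begin{equation}\label{dom}
T^*\theta^\infty(\cdot)T\approx_{G,\delta}d\sigma(\cdot)d .
\end{equation}

We use the following observation. Let $R\in\cL(L)$ be a projection, and let $y\in\cK(H)$ be positive with coefficients in $\overline{\spn}\langle L,RL\rangle$. Then $y$ lies in the ideal of $\cK(H\oplus RL)$ generated by $\cK(RL)$. So $y$ is a limit of finite sums $\sum T_i^*T_i$ with $T_i\in\cK(H,RL)$. In other words, $y$ is a limit of operators $T^*R^\infty T$ with $T\in\cK(H,L^\infty)$ and $\|T\|^2\le\|y\|+1$.

If the claim fails, choose a counterexample $(\theta_m,\sigma_m,d_m)$ for each $m$. Consider the maps $\Theta=(0\oplus\theta_m^\infty)_m$ and $\chi=(d_m\sigma_m(\cdot)d_m\oplus0)_m$ from $A^+$ to
$$\textstyle\prod_m\cL(H_m\oplus L_m^\infty)\big/\bigoplus_m\cL(H_m\oplus L_m^\infty).$$
The bound on $\|T\|$ in the observation does not depend on $m$. Hence $\chi(A_k)$ lies in the ideal generated by $\Theta(e_k)$, for every $k$. Likewise, $\chi(1)$ lies in the ideal generated by the projection $R_0$ onto the modules $(L_m^0)^\infty$.

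Let $a\in A^+$ be positive. If $a\in A$, the ideal generated by $a$ is the closed sum of the $A_k$ it contains. If $a\notin A$, then $\Theta(a)R_0$ is a nonzero multiple of $R_0$. In both cases $\chi(a)$ lies in the ideal generated by $\Theta(a)$. Apply Theorem \ref{gabe}(i), pass to a large coordinate $m$, and compress the $T_i$ to operators $H_m\to L_m^\infty$. Since $(L_m^\infty)^n\cong L_m^\infty$, their column satisfies \eqref{dom}. This is a contradiction.

\emph{Step 2.} Let $G$ consist of $1$ and of the elements $a$ and $a^*a$ for $a\in F\cup F^*$. Let $\delta$ be small in terms of $F$ and $\eps$, and let $m(F,\eps)$ be given by Step 1. Note that $\sigma^\infty$ also satisfies (a) and (b).

A quasicentral approximate unit provides positive contractions $g_j,d_j\in\cK(H^\infty)$ with $d_jg_j=g_j$, with $\sum g_j^2=1$ strictly, and with $\sum g_j\sigma^\infty(\cdot)g_j\approx_{G,\delta}\sigma^\infty$. Choose $T_j$ for $d_j$ by Step 1. As $1\in G$, the $T_j$ are uniformly bounded. So $V\xi=(T_jg_j\xi)_j$ defines an adjointable operator $H^\infty\to(L^\infty)^\infty\cong L^\infty$, and
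$$V^*\theta^\infty(\cdot)V\approx_{G,2\delta}\sigma^\infty.$$
Let $V_0$ be the isometry $V(V^*V)^{-1/2}$. Expanding the square gives
$$\|\theta^\infty(a)V_0-V_0\sigma^\infty(a)\|^2=O(\delta),\qquad a\in F\cup F^*,$$
with a constant depending only on $F$. Thus, up to $\eps/2$ on $F$, the map $\theta^\infty$ is unitarily equivalent to $\theta'\oplus\sigma^\infty$, where $\theta'$ is its compression by $1-V_0V_0^*$. Since $\sigma^\infty\oplus\sigma\cong\sigma^\infty$, the lemma follows.
\end{proof}

\section{Trace-kernel ideals}

\begin{notion}\label{setting}
In this section and the next, $A\in\cA$ and $B\in\cA_\cZ$ are stable, and $\alpha:\K_0(A)\to\K_0(B)$ is a positive homomorphism. Let $(e_k)$ be projections of $A$ which represent all of $\K_0^+(A)$. Choose projections $q_k\in B$ with $[q_k]=\alpha[e_k]$. Put
$$A_k=I_{e_k},\quad A_k^0=\spn Ae_kA,\quad B_k=I_{q_k},\quad \T_k=\T_{q_k}(B),$$
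$$D=B_\infty,\quad D_k=(B_k)_\infty .$$
Define a seminorm on $B$ by
$$\nu_k(b)=\inf\Big\{\|b-b'\|+\sup_{\tau\in\T_k}\|b'\|_{2,\tau}:\ b'\in B_k\Big\}.$$
For $b=(b_n)\in D$ put $\nu_k(b)=\limsup\nu_k(b_n)$. We have $\nu_k(b)\le\|b\|$ and $\nu_k(xby)\le\|x\|\nu_k(b)\|y\|$. Hence
$$J_k=\{b\in D:\nu_k(b)=0\}$$
is an ideal of $D$, and it is contained in $D_k$.

For each $m$, we regard $A$, $B$ and $D$ as $m$-algebras through the ideals $A_k$, $B_k$ and $D_k$. We write $D^\circ$ for the same algebra $D$ with the ideals $J_1,\dots,J_m$. Their intersections are denoted by $J_S$. The identity map $j:D^\circ\to D$ is equivariant.

We record three properties.
\begin{itemize}
\item[(J1)] A projection lies in $J_k$ if and only if it lifts to projections $p_n\in B_k$ with $\sup_{\T_k}\tau(p_n)\to0$. Indeed, if $\|p_n-b'\|<1/2$ with $b'\in B_k$, then $p_n\le4p_nb'^*b'p_n$.
\item[(J2)] If $e_l\in A_k$, then $J_l\subset J_k$. Indeed, each $\tau\in\T_k$ restricts on $B_l$ to zero or to $\tau(q_l)$ times an element of $\T_l$, and $\tau(q_l)$ is bounded on $\T_k$.
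\item[(J3)] If $y\in\spn Dq_kD$, then $\nu_k(y)\le\sup\{\|y\|_{2,\tau}:\tau\in\T_{q_k}(D)\}$. To see this, lift $y=\sum a_iq_kb_i$ term by term. Then $\tau(y_n^*y_n)=\tau(s_n)$ for $\tau\in\T_k$, where $s=\sum_{i,l}q_ka_i^*a_lq_kb_lb_i^*q_k$. Now evaluate limit traces on $s\in q_kDq_k$.
\end{itemize}
\end{notion}

\begin{lemma}\label{Kker}
For every finite $S$ we have $\K_1(J_S)=\K_1(D_S)$, and $\K_0(D_S)$ is the direct sum of $\K_0(J_S)$ and a $\Q$-vector space. Thus Lemma \ref{compare} applies to $j:D^\circ\to D$.
\end{lemma}
\begin{proof}
We may assume that $S\ne\emptyset$ and that $q_k\ne0$ for $k\in S$. Note that $D_S=(B_S)_\infty$, and that \ref{ranks} applies to $D$.

Let $k\in S$. An element of $\K_1(D_k)$ is represented by unitaries $u_n\in p_nBp_n$, with projections $p_n\in B_k$. By Lemma \ref{regular} and stability, there are projections $g_n\in B_k$ orthogonal to $p_n$ with $0<\tau(g_n)<1/n$ on $\T_k$. They are full in $B_k$. By stable rank one there are unitaries $w_n\in g_nBg_n$ with $[w_n]=[u_n]$, and $u_n+w_n^*$ is connected to the identity in the corner of $p_n+g_n$. In real rank zero such a unitary is a limit of unitaries with finite spectrum \cite{Lin1}. Hence $(u_n+w_n^*)_n$ is an exponential, and $[(u_n)]=[(w_n)]\in\K_1(J_k)$. The first assertion now follows from \eqref{meet}.

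By stability and cancellation, $\K_0(D_S)=\prod\K_0(B_S)/\bigoplus\K_0(B_S)$. We claim that
\begin{equation}\label{K0J}
\K_0(J_k)=\Big\{(y_n)\in\K_0(D_k):\ \sup_{\tau\in\T_k}|\tau(y_n)|\to0\Big\}.
\end{equation}
One inclusion is (J1). For the other, take $\eps_n\to0$ with $|\tau(y_n)|<\eps_n$ on $\T_k$. Lemma \ref{regular} gives projections $p_n'$ with $\eps_n<\tau(p'_n)<3\eps_n$, and then projections $p_n$ with $[p_n]=y_n+[p'_n]$. Both sequences lie in $J_k$, which proves the claim.

By \eqref{meet} and \eqref{K0J}, the group $Q=\K_0(D_S)/\K_0(J_S)$ is torsion free. Let $(y_n)\in\K_0(D_S)$. Write $y_n$ as a difference of two projections of $B_S$, and apply Lemma \ref{regular}(ii) to each of them with $t=1/n!$. We obtain $z_n\in\K_0(B_S)$ with
$$|\tau(y_n-n!z_n)|<1/n,\qquad\tau\in\T_k,\ k\in S.$$
The formula $t\mapsto(t\,n!\,z_n)_n$, which makes sense for large $n$, defines a homomorphism $\Q\to\K_0(D_S)$. It sends $1$ to $(y_n)$ modulo $\K_0(J_S)$. So $Q$ is a $\Q$-vector space, and lifting a basis in this way gives a section.
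\end{proof}

The next lemma applies Connes's theorem at several scales at once. The Hahn--Banach step is modelled on \cite{HKW,BBSTWW}.

\begin{lemma}\label{hyper}
Let $F_k\subset A_k^0$ be finite sets for $k\le m$, and let $\delta>0$. There are finitely many finite-dimensional subalgebras $C_i\subset A$, cpc maps $\Psi_i:A\to C_i$ with $\Psi_i(A_k)\subset A_k$ for $k\le m$, and weights $\lambda_i\geq0$ with sum $1$, such that
\begin{gather*}
\sum_i\lambda_i\|\Psi_i(x)-x\|_{2,\tau}^2<\delta,\qquad
\Big|\sum_i\lambda_i\tau(\Psi_i(e_k))-1\Big|<\delta,\\
\sum_i\lambda_i\tau\big(\Psi_i(x^*x)-\Psi_i(x)^*\Psi_i(x)\big)<\delta
\end{gather*}
for all $k\le m$, $x\in F_k$ and $\tau\in\T_{e_k}(A)$.
\end{lemma}
\begin{proof}
\emph{Step 1.} We first find a single map $\Psi$ which satisfies the inequalities for finitely many given pairs $(k,\tau)$. Let $z_k\in A^{**}$ be the unit of $A_k^{**}$, and extend each given $\tau$ to a normal trace on $z_kA^{**}$. For $\emptyset\neq S\subset\{1,\dots,m\}$ put
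$$z_S=\prod_{k\in S}z_k\prod_{k\notin S}(1-z_k).$$

There are mutually orthogonal projections $p_S\in A_S$ with $z_Sp_S$ as close to $z_S$ as we like in the $\sigma$-strong topology. Indeed, choose distinct nonzero reals $t_S$. By Kaplansky's theorem, $\sum t_Sz_S$ is the limit of a bounded net of self-adjoint elements of $A$ with finite spectrum. Their spectral projections for small intervals about the $t_S$ are orthogonal projections $p_S'\in A$ which converge to $z_S$. Take $p_S$ from an approximate unit of projections of $p_S'A_Sp_S'$, and note that $z_S$ lies under the unit of $A_S^{**}$.

Put $P=\sum z_Sp_S$. For $x\in A_k^0$, the functional $\tau(x^*\,\cdot\,x)$ is bounded and normal. So we can make $\|x-PxP\|_{2,\tau}$ as small as we like, for the given pairs and for $x\in F_k\cup\{e_k\}$. Then the map $a\mapsto PaP$ satisfies the three strict inequalities. Fix such projections $p_S$.

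Let $\tau_S$ be the sum of the restrictions to $p_SAp_S$ of the given traces with $k\in S$. It is a bounded trace, and its GNS von Neumann algebra $\mathcal N_S$ is hyperfinite \cite{Con}. Choose a trace-preserving conditional expectation $\mathbb E_S$ of $\mathcal N_S$ onto a large finite-dimensional subalgebra $C_S$. The algebra $\ell^\infty(p_SAp_S)$ has real rank zero and maps onto the tracial ultrapower of $\mathcal N_S$. Finite-dimensional algebras lift along such maps. Hence there are homomorphisms $\gamma_S:C_S\to p_SAp_S$ arbitrarily close to the inclusion $C_S\subset\mathcal N_S$ in $\|\cdot\|_{2,\tau_S}$. Using the normal surjection $p_SA^{**}p_S\to\mathcal N_S$, define
$$\Psi(a)=\sum_S\gamma_S\mathbb E_S(z_Sp_Sap_S).$$
This is a cpc map into $\bigoplus\gamma_S(C_S)$. For $a\in A_k$ only the terms with $k\in S$ survive, so $\Psi(A_k)\subset A_k$. For the given pairs $(k,\tau)$ and any finitely many $a\in A_k$, we can make $\|\Psi(a)-PaP\|_{2,\tau}$ arbitrarily small. Both elements lie in the corner of the fixed projection $\sum_{S\ni k}p_S$, which has finite trace. Hence $\Psi$ satisfies the inequalities as well.

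\emph{Step 2.} Consider all cpc maps $\Psi$ into finite-dimensional subalgebras $C\subset A$ with $\Psi(A_k)\subset A_k$ for $k\le m$. Note that $C\cap A_k\subset A_k^0$. Splitting the absolute value into two conditions, we associate with $\Psi$ a finite tuple $g(\Psi)$ of continuous affine functions, each defined on some $\T_{e_k}(A)$. We need a convex combination of these tuples with all components less than $\delta$.

If there is none, the Hahn--Banach theorem gives a state on the direct sum of the spaces of affine functions which is at least $\delta$ on every $g(\Psi)$. Such a state is a convex combination of evaluations, one for each component. This contradicts Step 1.
\end{proof}

\begin{definition}
For a cpc map $f:A\to D$, put $\Delta_f(a,b)=f(ab)-f(a)f(b)$. We call $f$ a \emph{tracial morphism} if the following hold for every $k$:
\begin{itemize}
\item[(T1)] $f(A_k)\subset D_k$, and $\Delta_f(x^*,x)\in J_k$ for $x\in A_k$;
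\item[(T2)] some projection $r_k\in D_k$ satisfies $f(e_k)-r_k\in J_k$ and $[r_k]-[q_k]\in\K_0(J_k)$.
\end{itemize}
\end{definition}

\begin{proposition}\label{trexist}
A tracial morphism exists.
\end{proposition}
\begin{proof}
Fix a dense sequence in each $A_k^0$, beginning with $e_k$. Apply Lemma \ref{hyper} with $m=n$, with $\delta=1/n$, and with $F_k$ the first $n$ terms of this sequence. For $\tau\in\T_k$, let $\tau'\in\T_{e_k}(A)$ be the trace which induces $\tau\circ\alpha$ (see \ref{traces}).

Let $\eta>0$. For each simple summand of $C_i$, with minimal projection $d$, apply Lemma \ref{regular}(ii) with $t=\lambda_i$ and error $\eta$ to a projection of class $\alpha[d]$. (If $\alpha[d]=0$, take the zero projection.) Since $B$ is stable, there are homomorphisms $\gamma_i:C_i\to B$ with orthogonal ranges which send minimal projections to the classes so obtained. They map $C_i\cap A_k$ into $B_k$, and
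$$|\tau(\gamma_i(y))-\lambda_i\tau'(y)|\le\eta\,\tau'(y),\qquad 0\le y\in C_i\cap A_k,\ \tau\in\T_k.$$
Put $f_n=\sum\gamma_i\Psi_i$. This is a cpc map into a finite-dimensional subalgebra, and $f_n(A_k)\subset B_k$ for $k\le n$. If $\eta$ is small, then
$$\tau(\Delta_{f_n}(x^*,x))<2/n,\qquad|\tau(f_n(e_k))-1|<2/n$$
for $k\le n$, $x\in F_k$ and $\tau\in\T_k$. Thus $f=(f_n)$ satisfies (T1).

Let $r_{k,n}$ be the spectral projection of $f_n(e_k)$ for $[1/2,1]$. Then $|f_n(e_k)-r_{k,n}|\le2\Delta_{f_n}(e_k,e_k)$. Together with \eqref{K0J}, this gives (T2).
\end{proof}

\begin{proposition}\label{trunique}
Let $\varphi,\psi:A\to D$ be homomorphisms which both induce $\K_0(\iota)\circ\alpha$. There is a unitary $u\in D^+$ with $u^*\psi(x)u-\varphi(x)\in J_k$ for all $k$ and all $x\in A_k$.
\end{proposition}
\begin{proof}
Choose a corner $PDP$ which contains both ranges. By cancellation, $\varphi(e_k)\sim\psi(e_k)\sim q_k$. For $\tau\in\T_{q_k}(D)$, the traces $\tau\varphi$ and $\tau\psi$ in $\T_{e_k}(A)$ agree on projections, so they are equal.

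Take $C_i,\Psi_i,\lambda_i$ from Lemma \ref{hyper}. By cancellation there are unitaries $u_i\in PDP$ with $u_i\varphi(y)=\psi(y)u_i$ for $y\in C_i$. Choose a unital copy of $\cZ$ in $PDP$ which commutes with $\varphi(A)$, $\psi(A)$ and the $u_i$. It contains orthogonal positive contractions $z_i$ with $\tr(z_i^2)\le\lambda_i$ and $\sum\tr(z_i^2)>1-\delta$. Put $v=\sum u_iz_i$. Then $v^*v=vv^*=\sum z_i^2$.

Let $x\in F_k$ and $\tau\in\T_{q_k}(D)$. If $y\in\spn Dq_kD$ lies in $PDP$ and commutes with $\cZ$, then $\tau(y^*yz)=\tau(y^*y)\tr(z)$ for $z\in\cZ$, because $\cZ$ has a unique trace. Therefore
\begin{align*}
\|v\varphi(x)-\psi(x)v\|_{2,\tau}^2&=\sum\tr(z_i^2)\|u_i\varphi(x)-\psi(x)u_i\|^2_{2,\tau}\\
&\le4\sum\lambda_i\|x-\Psi_i(x)\|_{2,\tau\varphi}^2<4\delta .
\end{align*}
Similarly, $\|(P-v^*v)\varphi(x)\|_{2,\tau}^2$ and $\|\psi(x)(P-vv^*)\|_{2,\tau}^2$ are at most $\delta\|x\|^2_{2,\tau\varphi}$.

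By (J3) and the diagonal argument, there is a contraction $v\in PDP$ such that
$$v\varphi(x)-\psi(x)v,\qquad(P-v^*v)\varphi(x),\qquad\psi(x)(P-vv^*)$$
lie in $J_k$ for all $k$ and $x\in A_k$. By stable rank one, $v$ lifts to a sequence of invertible elements of corners of $B$. So $v=u|v|=|v^*|u$ for a unitary $u\in PDP$. Since $P-|v|=(P+|v|)^{-1}(P-v^*v)$, and likewise for $v^*$, we have
$$u\varphi(x)=v\varphi(x)=\psi(x)v=\psi(x)u\quad\text{modulo }J_k.$$
The unitary $u+1-P$ is as required.
\end{proof}

We next confine the failure of multiplicativity to a submodule which is small at every scale. The argument is the one which shows that the trace-kernel ideal is a $\sigma$-ideal \cite{KR}.

\begin{lemma}\label{support}
Let $f$ be a tracial morphism. There is a positive contraction $c\in D$ which commutes with $f(A)$, acts as a unit on every $\Delta_f(a,b)$, and satisfies $cf(A_k)\subset J_k$ for all $k$.
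\end{lemma}
\begin{proof}
Stinespring's theorem gives $\Delta_f(a,x)^*\Delta_f(a,x)\le\|a\|^2\Delta_f(x^*,x)$. So $f(a)f(x)=f(ax)$ modulo $J_k$ for $a\in A$ and $x\in A_k$. Hence the closure of $f(A_k)+J_k$ is invariant under left multiplication by $\Cs(f(A))$, and each $\Delta_f(a,b)$ multiplies it into $J_k$. The ideal $I$ of $\Cs(f(A))$ generated by all $\Delta_f(a,b)$ thus satisfies $If(A_k)\subset J_k$ for all $k$. Apply the diagonal argument to a quasicentral approximate unit of $I$.
\end{proof}

\begin{notion}\label{H0}
We view a closed right ideal $H$ of $D$ as a Hilbert module, and identify $\cK(H)$ with the hereditary subalgebra $\overline{HH^*}$ of $D$. For $f$ and $c$ as above, put
$$H_0=\overline{(2c-1)_+D}.$$
Then $H_0$ is invariant under $f(A)$. The algebra $\cK(H_0)$ contains every element on which $c$ acts as a unit, in particular every $\Delta_f(a,b)$. The restriction of $f$ to $H_0$ is $m$-equivariant over $D^\circ$ for every $m$.
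\end{notion}

\begin{proposition}\label{room}
Let $f$ and $H_0$ be as in \ref{H0}. For $i\ge1$, let $F_i\subset A$ be finite, let $\eps_i>0$, and let $\sigma_i$ be a representation on $H_i$ which is $m(F_i,\eps_i)$-equivariant over $D^\circ$. Then there are countably generated closed right ideals $L_i$ of $D$, orthogonal to each other and to $H_0$, such that:

{\rm(i)} $L_i$ is invariant under $f(A)$, and $f|_{L_i}$ is a representation;

{\rm(ii)} there is a unitary $W_i:L_i\oplus H_i\to L_i$ with $\Ad W_i\circ(f|_{L_i}\oplus\sigma_i)\approx_{F_i,\eps_i}f|_{L_i}$.
\end{proposition}
\begin{proof}
Choose a projection $p_0\in D$ whose corner contains every $\langle H_i,H_i\rangle$. For each $k$, choose projections $p_{k,l}\in J_k$, $l\ge1$, which generate an ideal containing $\langle H_i,\sigma_i(A_k)H_i\rangle$ whenever $k\le m(F_i,\eps_i)$. Let $PDP$ contain $f(A)$ and $c$. Put
$$b=(1-2c)_+\in D^+,\qquad a_k=b^2f(e_k).$$
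Then $a_k\in D_k$ is a positive contraction, and $a_k-r_k\in J_k$ because $cf(e_k)\in J_k$.

We claim that there are contractions $h,s_1,s_2,\ldots\in PDP$ which commute with $f(A)$ and $c$, and elements $w_{k,l}\in D$ of norm at most $2$, such that
\begin{equation}\label{repeat}
s_i^*s_j=\delta_{ij}h,\qquad p_{k,l}=w_{k,l}^*a_khw_{k,l}.
\end{equation}
By the diagonal argument, it suffices to achieve this with finitely many $s_1,\dots,s_N$. Take a unital copy of $\cZ$ in $PDP$ which commutes with $f(A)$ and $c$. By Glimm's lemma it contains $s_1,\dots,s_N$ with $s_i^*s_j=\delta_{ij}h$ and $\|h\|=1$.

Fix $k$ with $q_k\ne0$; otherwise $J_k=0$ and there is nothing to prove. Put $y=(a_k-\frac12)_+(h-\frac12)_+$. Since $\cZ$ is simple, the ideal generated by $y$ contains $(a_k-\frac12)_+$, which equals $r_k/2$ modulo $J_k$. By real rank zero there are a projection $g=(g_n)\in\overline{yDy}$ and an integer $M$ with $[r_k]\le M[g]$ in $\K_0(D_k/J_k)$. By (T2) and \eqref{K0J},
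$$\liminf_n\inf_{\tau\in\T_k}\tau(g_n)\ge1/M.$$
So (J1) and Lemma \ref{regular}(i) show that each $p_{k,l}$ is equivalent to a subprojection of $g$. Since $ga_khg\ge g/4$, the elements $w_{k,l}$ exist. Their bound does not depend on $N$, and the claim follows.

Choose partial isometries $t_j\in D$ with $t_i^*t_j=\delta_{ij}p_0$ and $Pt_j=0$. The right ideals
$$L^{(j)}=\overline{bs_jD}\oplus t_jD$$
are invariant under $f(A)$, and are orthogonal to each other and to $H_0$. As $\Delta_f(\cdot,\cdot)b=0$ and $f(A)t_j=0$, the map $f$ acts on $L^{(j)}$ as a representation. The unitary $bs_1d+t_1d'\mapsto bs_jd+t_jd'$ identifies it with the representation $\theta$ on $L=L^{(1)}$.

By \eqref{repeat}, the ideal $\overline{\spn}\langle L,\theta(e_k)L\rangle$ contains $a_kh$, and hence every $p_{k,l}$. The summand $L^0=t_1D$ is annihilated by $\theta$, and $p_0\in\langle L^0,L^0\rangle$. So Lemma \ref{absorb} applies to $\theta$ and each $\sigma_i$. Partition the indices $j$ into infinitely many infinite sets, and let $L_i$ be the closed sum of the $L^{(j)}$ over the $i$-th set.
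\end{proof}

\section{Existence and uniqueness}

We keep the notation of \ref{setting}. Note that a homomorphism $A\to D$ which induces $\K_0(\iota)\circ\alpha$ is $m$-equivariant for every $m$.

\begin{theorem}\label{unique}
Let $\varphi,\psi:A\to D$ be homomorphisms which induce $\K_0(\iota)\circ\alpha$. If $[\varphi]\equiv[\psi]$ in $\KK_m(A,D)$ for every $m$, then $\varphi$ and $\psi$ are approximately unitarily equivalent by unitaries of $D^+$.
\end{theorem}
\begin{proof}
By Proposition \ref{trunique} we may assume that $(\varphi-\psi)(A_k)\subset J_k$ for all $k$. Put $f=(\varphi+\psi)/2$. Then
$$\Delta_f(a^*,a)=\tfrac14|\varphi(a)-\psi(a)|^2,$$
so $f$ is a tracial morphism with $r_k=\varphi(e_k)$. Take $c$ and $H_0$ as in \ref{H0}. By the displayed formula, $c$ acts as a unit on $\varphi(a)-\psi(a)$. Thus these differences lie in $\cK(H_0)$, and $c$ commutes with $\varphi(A)$ and $\psi(A)$.

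The restrictions $\varphi_0,\psi_0$ to $H_0$ form a Cuntz pair over $D^\circ$. By (K3), $j_*[\varphi_0,\psi_0]=[\varphi]-[\psi]$. By Lemmas \ref{compare} and \ref{Kker}, $[\varphi_0,\psi_0]$ is negligible in $\KK_m(A,D^\circ)$ for every $m$.

Given $F$ and $\eps$, take $m=m(F,\eps)$. Lemma \ref{stable} gives a representation $\sigma$ on $H$, $m$-equivariant over $D^\circ$, and a unitary $u\in1+\cK(H_0\oplus H)$ with
$$\Ad u\circ(\varphi_0\oplus\sigma)\approx_{F,\eps}\psi_0\oplus\sigma .$$
Take $L$ and $W:L\oplus H\to L$ from Proposition \ref{room}. On $L$ we have $\varphi=\psi=f$. Put $\widehat H=H_0\oplus L\subset D$. Extend $u$ by the identity on $L$, and $W$ by the identity on $H_0$. Then $v=WuW^*$ is a unitary in $1+\cK(\widehat H)\subset D^+$. The element $v\varphi(a)v^*-\psi(a)$ lies in $\cK(\widehat H)$, so its norm can be computed on $\widehat H$. There it is less than $3\eps$ for $a\in F$.
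\end{proof}

\begin{definition}
A \emph{coherent lift} of $\alpha$ is a sequence of classes $x_m\in\KK_m(A,B)$, $m\ge1$, each inducing $\alpha$ on $\K_0(A)$, such that $x_{m+1}\equiv x_m$ in $\KK_m(A,B)$.
\end{definition}

\begin{theorem}\label{exist}
For every coherent lift $(x_m)$ of $\alpha$, there is a homomorphism $\varphi:A\to B$ with $\K_0(\varphi)=\alpha$ and $[\iota\varphi]\equiv[\iota]x_m$ in $\KK_m(A,D)$ for all $m$.
\end{theorem}
\begin{proof}
Let $f$ be a tracial morphism, and take $c$ and $H_0$ as in \ref{H0}. Let $P$ be a projection whose corner contains $f(A)$ and $c$. By (K3), enlarging $P$ does not affect the classes below.

\emph{Step 1: stable lifts.} Fix $m$. The map $f|_{H_0}$ has a class in $\KK^1_m(A,D^\circ)$. Over $D$, the module $\{\xi\in C([0,1],PD):\xi(0)\in H_0\}$ gives a homotopy from $f|_{H_0}$ to $f|_{PD}$, and the latter takes compact values. Hence $j_*[f|_{H_0}]=0$. By Lemma \ref{compare}(i), $[f|_{H_0}]=0$. Lemma \ref{lift} gives representations $\sigma$ on $H$ and
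$$\rho=f\oplus\sigma+\kappa\quad\text{on }H_0\oplus H,\qquad\kappa:A\to\cK(H_0\oplus H),$$
both $m$-equivariant over $D^\circ$.

The same formula defines a representation on $PD\oplus H$, which we also call $\rho$. Indeed, its multiplicative defects lie in $\cK(H_0\oplus H)$ and vanish on $H_0\oplus H$. We obtain a class $z=[\rho,0\oplus\sigma]\in\KK_m(A,D)$.

Let $S\ne\emptyset$ and $e_l\in A_S$. Modulo $J_S$, the operators $\sigma(e_l)$ and $\kappa(e_l)$ vanish, and $f(e_l)=r_l$ by (J2). Hence $z[e_l]-[q_l]\in\K_0(J_S)$ by (T2). The classes $[e_l]$ generate $\K_0(A_S)$, and $\K_1(D_S)=\K_1(J_S)$. So $[\iota]x_m-z$ maps $\bK(A)$ into $\bK(D^\circ)$. By Lemma \ref{compare}(ii), it is the class of a Cuntz pair over $D^\circ$. After adding the two members of this pair to $\rho$ and $\sigma$, we have
\begin{equation}\label{class}
[\rho,0\oplus\sigma]=[\iota]x_m .
\end{equation}

\emph{Step 2: comparison of successive lifts.} Choose increasing finite sets $F_n$ whose union is a dense $\Q[i]$-$*$-subalgebra of $A$. Put $\eps_n=2^{-n}$, and choose strictly increasing integers $m_n\ge m(F_n,\eps_n)$. Let $H_n,\sigma_n,\kappa_n,\rho_n$ be given by Step 1 for $m=m_n$. We extend $\kappa_n$ by zero on any further summands.

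On $H_0\oplus H_n\oplus H_{n+1}$, the representations
$$\rho_n'=f\oplus\sigma_n\oplus\sigma_{n+1}+\kappa_n,\qquad\rho_n''=f\oplus\sigma_n\oplus\sigma_{n+1}+\kappa_{n+1}$$
form an $m_n$-equivariant Cuntz pair over $D^\circ$. By (K1), (K3) and \eqref{class},
$$j_*[\rho_n',\rho_n'']=[\iota](x_{m_n}-x_{m_{n+1}}).$$
This class is negligible, and so is $[\rho'_n,\rho''_n]$ by Lemma \ref{compare}(iii). Lemma \ref{stable} gives a representation $\sigma_n'$ on $H_n'$, $m_n$-equivariant over $D^\circ$, and a unitary $u_n$ with $u_n-1$ compact, such that
\begin{equation}\label{succ}
\Ad u_n\circ(\rho_n'\oplus\sigma_n')\approx_{F_n,\eps_n}\rho_n''\oplus\sigma_n'.
\end{equation}

\emph{Step 3: a homomorphism into $D$.} Apply Proposition \ref{room} to all the $\sigma_n$ and $\sigma_n'$, with tolerances $(F_n,\eps_n)$. We get right ideals $L_n,L_n'$ and unitaries $W_n,W_n'$. Put
$$\widehat H=H_0\oplus\bigoplus_n(L_n\oplus L_n'),$$
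and enlarge $P$ so that $\widehat H\subset PD$. Extend $W_n$ by the identity to a unitary $\widehat H\oplus H_n\to\widehat H$. Define
$$g_n=f+W_n\kappa_n(\cdot)W_n^*:A\to D.$$
This map is linear and $*$-preserving, has norm at most $3$, and sends $A_k$ into $D_k$ for $k\le m_n$. On $\widehat H$ it agrees, up to $\eps_n$ on $F_n$, with the representation $\Ad W_n\circ\rho_n$. Its multiplicative defects lie in $\cK(\widehat H)$, so their norms can be computed on $\widehat H$. Hence $(g_n)$ is asymptotically multiplicative.

The unitaries $W_n$, $W_{n+1}$ and $W_n'$ involve different summands of $\widehat H$. They combine to a unitary
$$W:\widehat H\oplus H_n\oplus H_{n+1}\oplus H_n'\to\widehat H.$$
Extend $u_n$ by the identity, and put $v_n=Wu_nW^*\in1+\cK(\widehat H)\subset D^+$. The element $v_ng_n(a)v_n^*-g_{n+1}(a)$ lies in $\cK(\widehat H)$. By \eqref{succ}, its norm is less than $3\eps_n$ for $a\in F_n$. Put $V_n=v_1^*\cdots v_{n-1}^*$. Then $\Ad V_n\circ g_n$ converges pointwise to a homomorphism $\Phi:A\to PDP$, and $\Phi(A_k)\subset D_k$ for all $k$.

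\emph{Step 4: the class of $\Phi$.} Restrict $\rho_n$ and $g_n\oplus\sigma_n$ to $\widehat H\oplus H_n$, and pull them back along
$$W_n\oplus1:\widehat H\oplus H_n\oplus H_n\to\widehat H\oplus H_n.$$
Up to $\eps_n$ on $F_n$, both become $f\oplus\sigma_n\oplus\sigma_n+\kappa_n$. For $\rho_n$ the term $\kappa_n$ acts on $H_0$ and the second copy of $H_n$. For $g_n\oplus\sigma_n$ it acts on $H_0$ and the first copy. These two maps are conjugate by the flip of the two copies. The flip has the form $e^{ih}$, where $h$ commutes with $f\oplus\sigma_n\oplus\sigma_n$. So Lemma \ref{exp} gives a unitary $w_n\in1+\cK(\widehat H\oplus H_n)$ with
$$\Ad w_n\circ\rho_n\approx_{F_n,3\eps_n}g_n\oplus\sigma_n .$$
The difference of the two sides lies in $\cK(\widehat H\oplus H_n)$, so the estimate also holds on $PD\oplus H_n$.

It follows that the differences of the Cuntz pairs
$$\big(\Phi\oplus\sigma_n,\ \Ad((V_n\oplus1)w_n)\circ\rho_n\big)$$
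tend to zero pointwise. Fix $m$, and let $m_n\ge m$. By \eqref{class}, the $n$-th pair has class $[\Phi]-[\iota]x_{m_n}$ in $\KK_m(A,D)$. The class $[\iota](x_{m_n}-x_m)$ is represented by arbitrarily close pairs. Taking direct sums, we get $[\Phi]\equiv[\iota]x_m$. In particular, $\K_0(\Phi)=\K_0(\iota)\circ\alpha$.

\emph{Step 5: a homomorphism into $B$.} Every reparametrization $\eta^*:D\to D$ is equivariant and satisfies $\eta^*\iota=\iota$. Hence $[\eta^*\Phi]\equiv[\iota]x_m\equiv[\Phi]$ for all $m$. By Theorem \ref{unique}, we may apply Theorem \ref{gabe}(ii) with the unital algebra $B^+$. So $\Phi$ is unitarily equivalent to $\iota\varphi$, where $\varphi$ takes values in $B^+\cap D=B$. Conjugation by a unitary multiplier of $D$ does not change the classes $[\Phi]$. Since $\K_0(\iota)$ is injective, $\K_0(\varphi)=\alpha$.
\end{proof}

We now drop the assumption of stability. Coherent lifts then refer to $A\otimes\cK$ and $B\otimes\cK$.

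\begin{theorem}\label{iso}
Let $A,B\in\cA_\cZ$, and let $\alpha:\K_0(A)\to\K_0(B)$ be an isomorphism of ordered scaled groups. Suppose that $\alpha$ has a coherent lift $(x_m)$ consisting of invertible classes. Then there is an isomorphism $A\to B$ which agrees with $x_1$ on total {\rm K}-theory.
\end{theorem}
\begin{proof}
First let $A$ and $B$ be stable. The $q_k$ represent all of $\K_0^+(B)$, so the roles of $A$ and $B$ can be exchanged. Since
$$x_{m+1}^{-1}-x_m^{-1}=x_{m+1}^{-1}(x_m-x_{m+1})x_m^{-1},$$
the inverses form a coherent lift of $\alpha^{-1}$. Theorem \ref{exist} gives $\varphi:A\to B$ and $\psi:B\to A$. Let $\psi_\infty:B_\infty\to A_\infty$ be the induced map. For every $m$,
$$[\iota_A\psi\varphi]=[\psi_\infty][\iota_B\varphi]\equiv[\psi_\infty\iota_B]x_m=[\iota_A\psi]x_m\equiv[\iota_A].$$
By Theorem \ref{unique}, $\iota_A\psi\varphi$ and $\iota_A$ are approximately unitarily equivalent. Passing to coordinates, so are $\psi\varphi$ and ${\rm id}_A$. The same holds for $\varphi\psi$ and ${\rm id}_B$. Elliott's intertwining argument \cite{Ell} gives an isomorphism approximately unitarily equivalent to $\varphi$. It agrees with $x_1$ on $\uK(A)$, because negligible classes act as zero and $\uK(\iota)$ is injective.

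In general, use this isomorphism to view $A$ and $B$ as full hereditary subalgebras of $B\otimes\cK$ with the same scale. They have increasing approximate units of projections $(p_n)$ and $(p_n')$ with $[p_n]\le[p_n']\le[p_{n+1}]$. By cancellation there are partial isometries $v_1,v_2,\dots$, each extending the preceding one, such that
$$v_{2n-1}^*v_{2n-1}=p_n,\quad v_{2n-1}v_{2n-1}^*\le p_n',\quad v_{2n}v_{2n}^*=p_n',\quad v_{2n}^*v_{2n}\le p_{n+1}.$$
Then $a\mapsto\lim v_nav_n^*$ is an isomorphism $A\to B$. On each $p_nAp_n$ it is conjugation by a partial isometry, so it induces the identity of $\uK(B\otimes\cK)$.
\end{proof}

\section{Classification: K-pure algebras}

For $m$-algebras $A$ and $E$, let $\Hom^m_\Lambda(A,E)$ be the group of families of $\Lambda$-homomorphisms $\uK(A_S)\to\uK(E_S)$ which commute with the maps induced by inclusions. For K-pure algebras, the multicoefficient theorem of \cite{DL} has the following ideal-related form.

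\begin{proposition}\label{UMCT}
Let $A\in\cA$ be a {\rm K}-pure $m$-algebra, and let $E$ be a separable $m$-algebra. The natural map $\KK_m(A,E)\to\Hom_\Lambda^m(A,E)$ is surjective, and its kernel consists of the negligible classes.
\end{proposition}
\begin{proof}
Call a module \emph{elementary} if it has the form $\bigoplus_Si_S(G_S)$ with each $G_S$ finitely generated. We use the notation of \ref{filtration}. We show by induction on $j$ that every finite set of homogeneous elements of $M^{(j)}$ lies in an elementary submodule of $M^{(j)}$.

The image of the set in $i_{S_j}(G_j)$ lies in $i_{S_j}(G)$ for a finitely generated graded subgroup $G\subset G_j$. The surjection $M^{(j)}(S_j)=\K_*(A_{S_j})\to G_j$ has kernel $\K_*(A_{S_j}\cap A^{(j-1)})$. This kernel is pure because $A$ is K-pure. So the surjection has a section over $G$, and this gives a module section $i_{S_j}(G)\to M^{(j)}$. The given elements differ from elements in its range by elements of $M^{(j-1)}$. By induction, these differences lie in an elementary submodule of $M^{(j-1)}$. The sum of this submodule and the range of the section is direct, hence elementary.

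Thus $M=\bK(A)$ is the union of an increasing sequence of elementary submodules $M_n$. Write $M_n=\bK(R_n)$, where $R_n=\bigoplus_Si_S(R_{n,S})$ and each $R_{n,S}$ is separable and commutative with finitely generated K-theory. By \ref{total},
$$\KK_m(R_n,E)=\bigoplus_S\Hom_\Lambda(\uK(R_{n,S}),\uK(E_S))=\Hom^m_\Lambda(R_n,E).$$
By Theorem \ref{UCT}, the inclusions $M_n\subset M_{n+1}$ lift to classes in $\KK_m(R_n,R_{n+1})$. Let $R$ be the homotopy colimit of this sequence in the triangulated category $\mathcal B(X_m)$. Then $\bK(R)=M$, so Theorem \ref{UCT} identifies $R$ with $A$ in $\KK_m$.

Consequently $\uK(A_S)=\varinjlim\uK((R_n)_S)$ for every $S$, and the map in the statement becomes
$$\KK_m(R,E)\to\varprojlim\KK_m(R_n,E).$$
It is surjective by the Milnor sequence. A class in its kernel vanishes on $M$. By naturality of Theorem \ref{UCT}, its element of $\Ext^1$ restricts to zero on each $M_n$. So it is negligible by Lemma \ref{pext}. Conversely, negligible classes vanish on every $\uK(A_S)$.
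\end{proof}

\begin{proof}[Proof of Theorem \ref{mainA}]
Let $\beta:\uK(A)\to\uK(B)$ be the given isomorphism, and let $\alpha$ be its $\K_0$-component. We use the notation of \ref{setting} for the stabilizations. By K-pureness, the total K-theory of every ideal is a submodule of that of the algebra.

Clearly $\alpha(\K_0(A_k))=\K_0(B_k)$. If $\xi\in\uK(A_k)$ has zero $\K_0$-component, then $[e_k]+\xi$ is positive. So $[q_k]+\beta(\xi)$ is positive, which means that $\beta(\xi)\in\uK(B_k)$. By symmetry, $\beta(\uK(A_k))=\uK(B_k)$.

The ideal $A_S$ is the closure of the directed union of the $A_l$ with $e_l\in A_S$. The same holds in $B$, and $e_l\in A_S$ if and only if $q_l\in B_S$. Hence $\beta$ restricts to isomorphisms $\uK(A_S)\to\uK(B_S)$.

By Proposition \ref{UMCT}, these restrictions lift to a class $x_m\in\KK_m(A,B)$ for each $m$, and $x_{m+1}\equiv x_m$. Each $x_m$ is invertible on $\bK$, and therefore invertible. Now apply Theorem \ref{iso}.
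\end{proof}

\begin{remark}
The K-pure members of $\cA_\cZ$ are closed under K-pure extensions. This follows from \cite{AL} for K-pureness, from \cite{LR} for the ranks, from \cite{TW1} for $\cZ$-stability, and from the two-out-of-three property of the UCT. So for $\cZ$-stable algebras, the classification of K-pure extensions in \cite{AL} holds with no simplicity of the quotient and no stability of the ideal. The extension need not be unital, essential or full, and extensions may be iterated.
\end{remark}

\section{Classification: the general case}

\begin{proof}[Proof of Theorem \ref{mainB}]
Necessity is clear. Let $x\in\KK(X;A,B)$ be as in the statement, and let $\alpha$ be the map it induces on $\K_0$. Stabilize, and use the notation of \ref{setting}. Write $A_k=A(U_k)$ with $U_k\subset X$ open. Since $x$ restricts to a KK-equivalence over $U_k$,
$$\K_0(B(U_k))=\alpha(\K_0(A_k))=\K_0(B_k).$$
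Hence $B(U_k)=B_k$ by \ref{ranks}. The sets $U_1,\dots,U_m$ define a continuous map $X\to X_m$, and so a functor $\KK(X)\to\KK_m$. The images of $x$ under these functors form a coherent lift of $\alpha$ by invertible classes. Apply Theorem \ref{iso}.
\end{proof}

In two cases ordinary K-theory is enough, whether or not the algebras are K-pure.

\begin{corollary}\label{ordinary}
Let $A,B\in\cA_\cZ$.

{\rm(i)} If $A$ has finitely many ideals, then $A\cong B$ if and only if
$$(\K_*(A),\K_*^+(A),\Sigma A)\cong(\K_*(B),\K_*^+(B),\Sigma B).$$

{\rm(ii)} If $\K_1(A)=\K_1(B)=0$, then $A\cong B$ if and only if
$$(\K_0(A),\K_0^+(A),\Sigma A)\cong(\K_0(B),\K_0^+(B),\Sigma B).$$
\end{corollary}
\begin{proof}
(i) The isomorphism of ordered $\K_0$-groups identifies the ideal lattices. So it identifies both primitive ideal spaces with one finite space $X$. As in the proof of Theorem \ref{mainA}, positivity shows that $\K_*(A(U))$ is carried onto $\K_*(B(U))$ for every open $U$. By Theorem \ref{UCT}, the resulting isomorphism $\bK(A)\cong\bK(B)$ lifts to a $\KK(X)$-equivalence. This equivalence induces the given map on $\K_0(A)$, since the $\K_0$-groups of the smallest neighbourhoods of points generate $\K_0(A)$. Apply Theorem \ref{mainB}.

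(ii) By \ref{ranks}, all ideals of $A$ and $B$ have trivial $\K_1$. The $\Ext^1$ term of Theorem \ref{UCT} therefore vanishes in even degree, and $\KK_m(A,B)=\Hom(\bK(A),\bK(B))$. By \eqref{meet}, an order isomorphism of the $\K_0$-groups restricts to an isomorphism $\bK(A)\cong\bK(B)$ for every $m$. These form a coherent lift by invertible classes. Apply Theorem \ref{iso}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainC}]
AF algebras have the listed properties. Conversely, let $A\in\cA_\cZ$ have trivial $\K_1$ and unperforated $\K_0$. By Riesz decomposition, $\K_0(A)$ is a dimension group. By \cite{EHS} there is an AF algebra $B$ with the same ordered scaled $\K_0$-group. In view of Corollary \ref{ordinary}(ii), it remains to show that $B$ is $\cZ$-stable.

Let $q\in A\otimes\cK$ be a nonzero projection. By Lemma \ref{regular}(ii) there is a projection $p\le q$ with $\frac13<\tau(p)<\frac12$ for all $\tau\in\T_q(A\otimes\cK)$. By Lemma \ref{regular}(i), the elements $y=3[p]-[q]$ and $z=[q]-2[p]$ are positive and nonzero. They satisfy $[q]=2y+3z$.

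So every nonzero class in $\K_0^+(B)$ has such a decomposition. Apply this to the minimal projections of a unital finite-dimensional subalgebra of a corner of $B$. We obtain a unital copy of $M_2\oplus M_3$ in its relative commutant. Hence the corners of $B$ are approximately divisible, and so $\cZ$-stable \cite{TW2}. Their inductive limit $B$ is then $\cZ$-stable \cite{TW1}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AEGL} Q. An, S. Eilers, G. Gong and Z. Liu, \emph{Subhomogeneity in the classification of real rank zero $\Cs$-algebras}, arXiv:2411.02173.

\bibitem{ALL} Q. An, C. Li and Z. Liu, \emph{A latticed total K-theory}, arXiv:2408.15941.

\bibitem{AL} Q. An and Z. Liu, \emph{Total Cuntz semigroup, extension and Elliott conjecture with real rank zero}, arXiv:2303.06835.

\bibitem{ALZ} Q. An, Z. Liu and Y. Zhang, \emph{On the classification of certain real rank zero $\Cs$-algebras}, arXiv:1902.00124.

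\bibitem{Ben} R. Bentmann, \emph{Kirchberg $X$-algebras with real rank zero and intermediate cancellation}, J. Noncommut. Geom. 8 (2014); arXiv:1301.6652.

\bibitem{BR} B. Blackadar and M. R{\o}rdam, \emph{Extending states on preordered semigroups and the existence of quasitraces on $\Cs$-algebras}, J. Algebra 152 (1992).

\bibitem{BBSTWW} J. Bosa, N. Brown, Y. Sato, A. Tikuisis, S. White and W. Winter, \emph{Covering dimension of $\Cs$-algebras and 2-coloured classification}, Mem. Amer. Math. Soc. 257 (2019).

\bibitem{BG} B. Bouwen and J. Gabe, \emph{Towards a unified approach for classifying simple nuclear $\Cs$-algebras}, arXiv:2412.15968.

\bibitem{CGSTW} J. Carri\'on, J. Gabe, C. Schafhauser, A. Tikuisis and S. White, \emph{Classifying $*$-homomorphisms I: unital simple nuclear $\Cs$-algebras}, arXiv:2307.06480.

\bibitem{Con} A. Connes, \emph{Classification of injective factors}, Ann. of Math. 104 (1976).

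\bibitem{Dad} M. Dadarlat, \emph{On the topology of the Kasparov groups and its applications}, J. Funct. Anal. 228 (2005).

\bibitem{DE} M. Dadarlat and S. Eilers, \emph{Asymptotic unitary equivalence in KK-theory}, K-Theory 23 (2001).

\bibitem{DG} M. Dadarlat and G. Gong, \emph{A classification result for approximately homogeneous $\Cs$-algebras of real rank zero}, Geom. Funct. Anal. 7 (1997).

\bibitem{DL} M. Dadarlat and T. Loring, \emph{A universal multicoefficient theorem for the Kasparov groups}, Duke Math. J. 84 (1996).

\bibitem{Eff} E. Effros, \emph{On the structure theory of $\Cs$-algebras: some old and new problems}, Proc. Sympos. Pure Math. 38, Part 1, Amer. Math. Soc., 1982.

\bibitem{EHS} E. Effros, D. Handelman and C.-L. Shen, \emph{Dimension groups and their affine representations}, Amer. J. Math. 102 (1980).

\bibitem{Ell} G. Elliott, \emph{On the classification of $\Cs$-algebras of real rank zero}, J. Reine Angew. Math. 443 (1993).

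\bibitem{G1} J. Gabe, \emph{A new proof of Kirchberg's $\mathcal O_2$-stable classification}, J. Reine Angew. Math. 761 (2020); arXiv:1706.03690.

\bibitem{G2} J. Gabe, \emph{Classification of $\mathcal O_\infty$-stable $\Cs$-algebras}, Mem. Amer. Math. Soc. 293 (2024); arXiv:1910.06504.

\bibitem{Haa} U. Haagerup, \emph{Quasitraces on exact $\Cs$-algebras are traces}, C. R. Math. Acad. Sci. Soc. R. Can. 36 (2014).

\bibitem{HKW} I. Hirshberg, E. Kirchberg and S. White, \emph{Decomposable approximations of nuclear $\Cs$-algebras}, Adv. Math. 230 (2012).

\bibitem{Kir} E. Kirchberg, \emph{Das nicht-kommutative Michael-Auswahlprinzip und die Klassifikation nicht-einfacher Algebren}, in: $\Cs$-algebras (M\"unster, 1999), Springer, 2000.

\bibitem{KR} E. Kirchberg and M. R{\o}rdam, \emph{Central sequence $\Cs$-algebras and tensorial absorption of the Jiang--Su algebra}, J. Reine Angew. Math. 695 (2014).

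\bibitem{Lin1} H. Lin, \emph{Exponential rank of $\Cs$-algebras with real rank zero and the Brown--Pedersen conjectures}, J. Funct. Anal. 114 (1993).

\bibitem{Lin2} H. Lin, \emph{Stable approximate unitary equivalence of homomorphisms}, J. Operator Theory 47 (2002).

\bibitem{Lin3} H. Lin, \emph{Classification of simple $\Cs$-algebras of tracial topological rank zero}, Duke Math. J. 125 (2004).

\bibitem{LR} H. Lin and M. R{\o}rdam, \emph{Extensions of inductive limits of circle algebras}, J. London Math. Soc. 51 (1995).

\bibitem{MN} R. Meyer and R. Nest, \emph{$\Cs$-algebras over topological spaces: the bootstrap class}, M\"unster J. Math. 2 (2009).

\bibitem{Ror} M. R{\o}rdam, \emph{The stable and the real rank of $\cZ$-absorbing $\Cs$-algebras}, Internat. J. Math. 15 (2004).

\bibitem{S1} C. Schafhauser, \emph{A new proof of the Tikuisis--White--Winter theorem}, J. Reine Angew. Math. 759 (2020).

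\bibitem{S2} C. Schafhauser, \emph{Subalgebras of simple AF-algebras}, Ann. of Math. 192 (2020); arXiv:1807.07381.

\bibitem{TWW} A. Tikuisis, S. White and W. Winter, \emph{Quasidiagonality of nuclear $\Cs$-algebras}, Ann. of Math. 185 (2017).

\bibitem{TW1} A. Toms and W. Winter, \emph{Strongly self-absorbing $\Cs$-algebras}, Trans. Amer. Math. Soc. 359 (2007).

\bibitem{TW2} A. Toms and W. Winter, \emph{$\cZ$-stable ASH algebras}, Canad. J. Math. 60 (2008).

\bibitem{Zh} S. Zhang, \emph{A Riesz decomposition property and ideal structure of multiplier algebras}, J. Operator Theory 24 (1990).

\end{thebibliography}

\end{document}
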